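\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sch}{\mathcal S}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title{\sc Global Strichartz estimates for non trapping ultrahyperbolic operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
All global in time Strichartz estimates are shown to hold, with no loss of derivatives and no frequency cutoff, for non elliptic Schr\"odinger equations with non trapping long range coefficients. No spectral assumption is made. The only possible obstruction is a finite dimensional space of compactly supported eigenfunctions, which is trivial in the plane and for Lorentzian metrics with a time function.
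\end{abstract}

\section{Introduction}

Let $d\ge2$, $D=-i\nabla$, and let
$$
P=D\cdot g(x)D+b(x)\cdot D+D\cdot b(x)+V(x)
$$
be an operator on $\R^d$ with smooth real coefficients. The matrix $g=(g^{jk})$ is symmetric and invertible, but \emph{indefinite}. We study the equation
\begin{equation}\label{eq}
(D_t+P)u=F,\qquad u|_{t=0}=u_0\in L^2(\R^d).
\end{equation}
The model is $P_0=D\cdot g_0D$, where $g_0$ is diagonal with entries $\pm1$ and both signs occur. It appears in the modulation theory of water waves and in the Davey-Stewartson systems \cite{GS}. The kernel of $e^{-itP_0}$ has modulus $(4\pi|t|)^{-d/2}$. Hence, by \cite{KT}, this group maps $L^2$ to $L^q(\R;L^r(\R^d))$ for all admissible pairs, namely when
\begin{equation}\label{adm}
\frac2q+\frac dr=\frac d2,\qquad 2\le q\le\infty,\quad 2\le r<\infty .
\end{equation}

Our purpose is to extend this property to variable coefficients. We make two assumptions. The first one is that, for some $\nu>0$ and all $\alpha$,
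\begin{equation}\label{decay}
|\partial^\alpha(g-g_0)|+\jap x|\partial^\alpha b|+\jap x^2|\partial^\alpha V|\le C_\alpha\jap x^{-\nu-|\alpha|},
\qquad b=0,\ V=0\ \text{ if }d=2,
\end{equation}
with $\jap x=(1+|x|^2)^{1/2}$. Nothing is required to be small. The second one concerns the Hamiltonian field $H_p$ of $p(x,\xi)=\xi\cdot g(x)\xi$:
\begin{equation}\label{nt}
|x|\to\infty\ \text{ at both ends of each maximal integral curve of $H_p$ in }\{\xi\ne0\}.
\end{equation}
Then $P$ is essentially self-adjoint on the Schwartz space $\Sch$ (see \cite{NT,Va}, or Corollary \ref{sa}). We denote by $\Pi$ the orthogonal projection on the orthogonal complement of its eigenfunctions. To measure local smoothing, we fix $s>1/2$ and set
$$
Gu=\jap x^{-s}\jap D^{-1/2}\nabla u\quad(d=2),\qquad
Gu=\big(\jap x^{-s}\jap D^{-1/2}\nabla u,\ \jap x^{-1}u\big)\quad(d\ge3).
$$

\begin{theo}\label{main}
Assume \eqref{decay} and \eqref{nt}. For all admissible pairs $(q,r)$ and $(\tilde q,\tilde r)$, there is $C>0$ such that the solutions of \eqref{eq} satisfy
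\begin{equation}\label{str}
\|\Pi u\|_{L^q(\R;L^r)}+\|G\Pi u\|_{L^2(\R;L^2)}\le C\big(\|u_0\|_{L^2}+\|F\|_{L^{\tilde q'}(\R;L^{\tilde r'})}\big).
\end{equation}
\end{theo}

The projection is described by the next result, which is also a step of the proof.

\begin{theo}\label{spec}
Assume \eqref{decay} and \eqref{nt}.

\noindent{\rm (i)} The $L^2$ eigenfunctions of $P$ span a finite dimensional subspace of $C_0^\infty(\R^d)$.

\noindent{\rm (ii)} There is $C>0$ such that
\begin{equation}\label{res}
\|G(P-z)^{-1}\Pi G^*f\|_{L^2}\le C\|f\|_{L^2},\qquad z\in\mathbb C\setminus\R,\quad f\in\Sch .
\end{equation}

\noindent{\rm (iii)} We have $\Pi={\rm Id}$ in each of the following cases:
\begin{itemize}
\item $d=2$;
\item $g$ is Lorentzian and some smooth function has an everywhere timelike differential;
\item some $\psi\in C^\infty(\R^d;\R)$ satisfies $H_p^2\psi>0$ for $\xi\neq0$.
\end{itemize}
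\end{theo}

The last case applies with $\psi=|x|^2$ if $|g-g_0|+|x||\nabla g|$ is uniformly small, whatever the size of $b$ and $V$. We do not know whether eigenvalues can occur outside these three cases. If they do, $\Pi$ cannot be removed from \eqref{str}, since the scalar product of $e^{-itP}u_0$ with an eigenfunction has constant modulus.

The double endpoint $q=\tilde q=2$ is allowed in \eqref{str}, and it has a stationary consequence.

\begin{coro}\label{krs}
Assume \eqref{decay}, \eqref{nt} and $d\ge3$. There is $C>0$ such that
$$
\|\Pi u\|_{L^{2d/(d-2)}}\le C\|(P-z)u\|_{L^{2d/(d+2)}},\qquad z\in\mathbb C,\quad u\in\Sch .
$$
\end{coro}

For $P_0$, this is the uniform Sobolev inequality of Kenig, Ruiz and Sogge \cite{KRS} (see also \cite{JKL}). Guillarmou and Hassell \cite{GH} proved it for non trapping Riemannian metrics. Note that, for $d\ge3$, our class contains the pseudo-Riemannian Laplace-Beltrami operators, after conjugation by the square root of the volume density. Note also that, if $\Pi={\rm Id}$, the usual fixed point argument in $L^{2+4/d}(\R^{1+d})$ gives global existence and scattering for $(D_t+P)u=\pm|u|^{4/d}u$ with small $L^2$ data. This covers the cubic hyperbolic equation in the plane.

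Let us compare these statements with earlier work. For elliptic long range operators, global estimates were obtained by Bouclet and Tzvetkov \cite{BT} at high frequency, by Tataru \cite{Tat} for small perturbations, and by Marzuola, Metcalfe and Tataru \cite{MMT} for large ones. In \cite{MMT} an assumption on eigenvalues and resonances at zero is needed. In our case zero resonances turn out not to exist.

For non elliptic operators, local in time smoothing is due to Chihara \cite{Ch} and to Kenig, Ponce, Rolvung and Vega \cite{KPRV}. Salort \cite{Sa} and Mizutani and Tzvetkov \cite{MT} proved local in time Strichartz estimates with a loss of derivatives. The global estimates used by Ifrim, Pineau and Tataru \cite{IPT} for small solutions of quasilinear equations also lose derivatives. The closest result to ours is that of Taira \cite{T1}, to which we also refer for compactly supported perturbations. He obtains estimates without loss on bounded time intervals, assuming \eqref{decay}, \eqref{nt}, $b=V=0$, and in addition that $p$ Poisson commutes with an elliptic symbol. Theorem \ref{main} removes this last condition and is global in time.

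As for Theorem \ref{spec}, the limiting absorption principle away from zero was studied by Vasy \cite{Va} and Taira \cite{T2}. In \cite{T2} the metric is Lorentzian, and the hypotheses are otherwise weaker than ours: only null geodesics have to escape and $V$ may be long range. The zero energy and the general question of eigenvalues are left open there. The bound \eqref{res} is uniform through zero and up to infinity.

Here is an outline of the method. Since $P$ does not control $|D|$, its spectral cutoffs do not localize the frequency, and a solution cannot be split into frequency blocks which evolve independently. We therefore start with small perturbations of $P_0$, for which the exchange between dyadic blocks is small in a local smoothing norm. Each block is split into an outgoing and an incoming part. As in \cite{BT}, each part is treated by an Isozaki-Kitada parametrix \cite{IK}, which is used for all times of one sign and through its adjoint. The errors are absorbed by local smoothing, following the scheme of \cite{Tat}. A partition of unity, as in \cite{ST}, then reduces Theorem \ref{main} to \eqref{res}.

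We prove \eqref{res} by contradiction, as is done in \cite{MMT} in the elliptic case. This produces a solution of $Pu=Eu$, and the main point is to show that it decays rapidly even if $E=0$. Otherwise, a rescaling at infinity gives a non trivial solution of $P_0w=0$ on $\R^d\setminus0$ which radiates nothing along the null cone. For the Laplacian, $|x|^{2-d}$ is such a function. For an indefinite form there is none, because a polynomial which vanishes on the real null cone is divisible by the form. Finally, a Carleman estimate with cylindrical weights shows that $u$ has compact support.

Section 2 contains the calculus and the commutator estimates. In Section 3, Theorem \ref{main} is reduced to an estimate for small perturbations and to Theorem \ref{spec}. These are proved in Sections 4 and 5 respectively.

\section{Symbolic calculus and commutator estimates}

We may and do assume that
$$
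0<\nu\le\tfrac12,\qquad \tfrac12<s<\tfrac{1+\nu}2,\qquad\text{and we set}\quad \delta=\tfrac{1+\nu}2-s .
$$
We write $p_0(\xi)=\xi\cdot g_0\xi$ and $Q=D\cdot gD$. The norm $\|\cdot\|$ is that of $L^2(\R^d)$, and $\jap{\cdot,\cdot}$ is linear in its first argument.

Let $S^{m,l}$ be the class of symbols such that $|\partial_x^\alpha\partial_\xi^\beta a|\lesssim\jap\xi^{m-|\beta|}\jap x^{l-|\alpha|}$, and let $\Psi^{m,l}$ be the class of the corresponding, possibly matrix valued, operators $\Op(a)$. Let $H^{m,l}$ have the norm $\|u\|_{m,l}=\|\jap x^l\jap D^mu\|$. We use the calculus of \cite[Ch.~18]{Ho}. In particular $\Psi^{m,l}$ maps $H^{m',l'}$ to $H^{m'-m,l'-l}$, and each term of a symbolic expansion gains one order in both indices. The sharp G\aa rding inequality states that $\re\jap{\Op(a)u,u}\ge-C\|u\|_{m,l}^2$ if $0\le a\in S^{2m+1,2l+1}$.

Fix a smooth $\Theta(\xi)\in[0,1]$, equal to $0$ for $|\xi|\le1/2$ and to $1$ for $|\xi|\ge1$. We also write $\Theta$ for $\Theta(D)$. We have $G\in\Psi^{1/2,-s}$. The identities $\Theta=\Theta|D|^{-2}D\cdot D$ and $1=\jap D^{-2}(1+D\cdot D)$ give
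\begin{equation}\label{fact}
\Theta=HG,\quad H\in\Psi^{-1/2,s},\qquad\text{and, if }d\ge3,\quad 1=H_0G,\quad H_0\in\Psi^{-1/2,1}.
\end{equation}

\begin{lemm}\label{err}
Let $T\in\Psi^{1,-\infty}$. If $d=2$, assume also that $T=D\cdot T'D$ with $T'\in\Psi^{0,-\infty}$. Then $T=G^*BG$ with $B\in\Psi^{0,-\infty}$.
\end{lemm}

\begin{proof}
If $d\ge3$, take $B=H_0^*TH_0$. If $d=2$, write $T=G^*H^*THG+D\cdot(T'-\Theta T'\Theta)D$ and observe that $T'-\Theta T'\Theta\in\Psi^{-\infty,-\infty}$.
\end{proof}

We next recall the Rellich identity. If $Z$ is a real vector field, $c$ a real function and $M=Z\cdot\nabla+c$, integration by parts gives, with summation over repeated indices,
\begin{equation}\label{rel}
\re\jap{Qw,Mw}=\re\int\Big(g^{jk}\partial_jZ^l-\tfrac12Z\cdot\nabla g^{kl}+(c-\tfrac12\dv Z)g^{kl}\Big)\partial_kw\,\overline{\partial_lw}+\tfrac12\int(Qc)|w|^2 .
\end{equation}
When $Z=g\nabla\phi$ and $c=\frac12\dv Z$, the multiplier is skew-symmetric. We then call it $M_\phi$, and \eqref{rel} becomes
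\begin{equation}\label{vir}
\re\jap{Qw,M_\phi w}=\int\Big(\phi''(g\nabla w,g\nabla\bar w)+O(|\nabla g||\nabla\phi|)|\nabla w|^2-\tfrac14(Q^2\phi)|w|^2\Big).
\end{equation}
The first term is nonnegative for convex $\phi$, whatever the signature of $g$.

The non trapping condition is used through an escape function of Doi's type \cite{Do,Ch}. We give the construction since we need the symbol bounds.

\begin{lemm}\label{esc}
There is a real function $a$, homogeneous of degree $0$ in $\xi$, such that $\Theta a\in S^{0,0}$ and $H_pa\ge c\jap x^{-2s}|\xi|$ with $c>0$.
\end{lemm}

\begin{proof}
The field $\mathcal V=|\xi|^{-1}H_p$ induces a complete flow $\Phi_t$ on $\R^d\times\mathbb S^{d-1}$. Let $e_0=x\cdot g_0\xi/|\xi|$. Then $\mathcal Ve_0=2+O(\jap x^{-\nu})$, so outside a large ball we have $\mathcal Ve_0\ge1$, and also $H_p^2|x|^2>0$. An orbit which leaves this ball does not return. By \eqref{nt} and compactness, the time spent in the ball is uniformly bounded. Thus, for $T$ large, $e=\int_0^Te_0\circ\Phi_t\,dt$ satisfies
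$$
\mathcal Ve=\int_0^T(\mathcal Ve_0)\circ\Phi_t\,dt\ge1 .
$$
Differentiating the equations of the flow on $[0,T]$ shows that $\Theta e\in S^{0,1}$.

Let $\theta$ be smooth, odd and nondecreasing, with $\theta'\ge1$ on $[-\frac12,\frac12]$ and $\theta=1$ on $[1,\infty)$. For $\eta>0$ small, set
$$
a=\theta\Big(\frac e{\eta\jap x}\Big)\,(2-\rho^{1-2s}),\qquad\rho=(1+e^2+\eta^2\jap x^2)^{1/2}.
$$
The term of $\mathcal Va$ in which $\theta$ is differentiated is nonnegative, and is at least $(2\eta\jap x)^{-1}$ where $|e|\le\eta\jap x/2$. The other term is
$$
(2s-1)\rho^{-1-2s}\,\theta\cdot\big(e\,\mathcal Ve+\eta^2\jap x\mathcal V\jap x\big).
$$
It is at least $c\jap x^{-2s}$ where $|e|\ge\eta\jap x/2$. Elsewhere it is at least $-C\jap x^{-1}$, with $C$ independent of $\eta$. The result follows.
\end{proof}

\begin{prop}\label{hf}
Let $\sigma\in\R$. There are elliptic operators $B_\pm\in\Psi^{\sigma,0}$ and $c,C>0$ such that, for $\pm\im z>0$ and $w\in\Sch$,
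\begin{equation}\label{HF}
|\im z|\,\|B_\pm w\|^2+c\|\Theta w\|_{\sigma+1/2,-s}^2\le|\jap{B_\pm(P-z)w,B_\pm w}|+C\|w\|_{\sigma,-s-\delta}^2 .
\end{equation}
\end{prop}

\begin{proof}
Let $B=\Op(m)$ with $m=\jap\xi^\sigma\exp(\mp C_0\Theta a)$. We have $|H_p\log\jap\xi|\lesssim\jap x^{-1-\nu}|\xi|$ and $|H_p\Theta|\lesssim\jap x^{-1-\nu}$. Hence, if $C_0$ is large,
$$
\mp H_p(m^2)\ge c\,\Theta^2\jap x^{-2s}\jap\xi^{2\sigma+1}-C\jap x^{-1-\nu}\jap\xi^{2\sigma}.
$$
Furthermore $i[P,B^*B]-\Op(H_pm^2)\in\Psi^{2\sigma,-2}$, and
$$
\im\jap{B(P-z)w,Bw}=\tfrac12\jap{i[P,B^*B]w,w}-\im z\,\|Bw\|^2 .
$$
We conclude by the sharp G\aa rding inequality in $S^{2\sigma+1,-1}$.
\end{proof}

\begin{coro}\label{sa}
The operator $P$ is essentially self-adjoint on $\Sch$. For $\sigma\ge0$ and $|\im z|$ large enough, $(P-z)^{-1}$ maps $H^{\sigma,0}$ to $H^{\sigma+1/2,-s}$. In particular $G$ is bounded from the domain $\mathcal D(P)$ to $L^2$.
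\end{coro}

\begin{proof}
For any $\sigma\in\R$ we have $\|w\|_{\sigma,0}\lesssim\|B_\pm w\|+\|w\|_{\sigma-2,0}$ and $|z|\|w\|_{\sigma-2,0}\lesssim\|(P-z)w\|_{\sigma,0}+\|w\|_{\sigma,0}$. So, for $|\im z|$ large, \eqref{HF} gives
$$
\|w\|_{\sigma,0}+\|w\|_{\sigma+1/2,-s}\lesssim\|(P-z)w\|_{\sigma,0}.
$$
This extends to $w\in H^{\sigma+2,0}$. Using it with $\bar z$ and $-\sigma-2$, together with the Hahn-Banach theorem, we can solve $(P-z)w=f$ in $H^{\sigma+2,0}$ for every $f\in H^{\sigma+2,0}$. Since $H^{2,0}$ lies in the domain of the closure of $P$, all the assertions follow.
\end{proof}

\section{Reduction to small perturbations and to the resolvent}

We fix an admissible pair $(q,r)$ with $q<\infty$. On a time interval $I$, we set
$$
\Str=L^\infty L^2\cap L^qL^r,\qquad\Str'=L^1L^2+L^{q'}L^{r'} .
$$
No constant will depend on $I$. We call an operator \emph{$(\eps,N)$-small} if it has the form $P_0+\sum_R(W_R+W_R')$, where $R$ runs over $1,2,4,\dots$ and
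$$
W_R=D\cdot\gamma_R(x/R)D,\qquad W_R'=R^{-1}\big(b_R(x/R)\cdot D+D\cdot b_R(x/R)\big)+R^{-2}V_R(x/R).
$$
Here $\gamma_R$ (a symmetric matrix), $b_R$ and $V_R$ are smooth, real and supported in the unit ball, $W_R'=0$ if $d=2$, and
$$
\sum_R\eps_R\le\eps,\qquad\eps_R=\|(\gamma_R,b_R,V_R)\|_{C^N}.
$$
The following result is proved in Section 4.

\begin{prop}\label{small}
There are $\eps>0$ and $N$ with the following property. Let $P^\sharp$ be $(\eps,N)$-small, $I$ compact, $t_0\in I$ and $u\in C^1(I;\Sch)$. If $(D_t+P^\sharp)u=F+G^*f$, then
$$
\|u\|_\Str+\|Gu\|_{L^2L^2}\lesssim\|u(t_0)\|+\|F\|_{\Str'}+\|f\|_{L^2L^2}.
$$
\end{prop}

For $P$ itself, it gives the same estimate up to a localized term.

\begin{prop}\label{glue}
If $u\in C^1(I;\mathcal D(P))$ and $(D_t+P)u=F+G^*f$, then
\begin{equation}\label{GL}
\|u\|_\Str+\|Gu\|_{L^2L^2}\lesssim\|u(t_0)\|+\|F\|_{\Str'}+\|f\|_{L^2L^2}+\|\jap x^{-1}Gu\|_{L^2L^2}.
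\end{equation}
\end{prop}

\begin{proof}
Since $\Sch$ is a core and $L^1L^2\subset\Str'$, we may assume that $u\in C^1(I;\Sch)$. Decompose the coefficients of $P-P_0$ by a dyadic partition of unity in $x$. By \eqref{decay}, the piece at scale $R$ has $\eps_R=O(R^{-\nu})$. Keeping only large $R$, we get an $(\eps,N)$-small operator $P_0^\sharp$ which equals $P$ outside a closed ball.

Choose $\chi_1,\dots,\chi_J\in C_0^\infty$ with sum $1$ on this ball, $\chi_j$ being supported very near a point $x_j$. Let $g(x_j)=L_jg_0L_j^t$ and make the change of variables $x=x_j+\eta L_jy$, $t=\eta^2t'$. In the unit $y$ ball, the matrix $g$ becomes $g_0+O(\eta)$ in $C^N$. Cutting off the $O(\eta)$ term, we obtain an operator $P_j^\sharp=D\cdot g_jD$, with $g_j=g$ on ${\rm supp}\,\chi_j$, which is $(\eps,N)$-small in the new variables. The norms $\|Gu\|$ and $\|u\|_\Str$ are replaced by equivalent ones under such a change. Hence Proposition \ref{small} applies to $P_j^\sharp$.

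Let $A_j=\Theta\chi_j\Theta$ for $j\ge1$, and $A_0=1-\sum_{j\ge1}A_j$. Then
$$
(D_t+P_j^\sharp)A_ju=A_jF+A_jG^*f+T_ju,\qquad T_j=P_j^\sharp A_j-A_jP .
$$
The $A_j$ are bounded on $\Str'$. By \eqref{fact}, $A_jG^*=G^*(H^*\chi_j\Theta G^*)$ for $j\ge1$, so that $A_jG^*f=G^*f_j$ with $\|f_j\|\lesssim\|f\|$ for all $j\geq 0$. Each $T_j$ belongs to $\Psi^{2,-\infty}$ and its principal symbol vanishes for $|\xi|\ge1$, so $T_j\in\Psi^{1,-\infty}$. If $d=2$, it has the form required in Lemma \ref{err}, since $\Theta$ is divisible by $D$. Thus $T_j=G^*B_jG$ with $\|B_jGu\|\lesssim\|\jap x^{-1}Gu\|$. We apply Proposition \ref{small} to each $A_ju$ and sum.
\end{proof}

\begin{prop}\label{red}
Proposition \ref{small} and Theorem \ref{spec} imply Theorem \ref{main} and Corollary \ref{krs}.
\end{prop}

\begin{proof}
By Theorem \ref{spec} (i), $\Pi$ is bounded on every Lebesgue space. Moreover
\begin{equation}\label{PiG}
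\Pi G^*f=G^*f',\qquad\|f'\|\lesssim\|f\| .
\end{equation}
Indeed $\Pi={\rm Id}$ if $d=2$, and if $d\ge3$ we take $f'=f-H_0^*(1-\Pi)G^*f$. For $F\in C_0^\infty(\R;\Sch)$, let
$$
\mathcal R_\pm F(t)=i\int_{\mp\infty}^te^{-i(t-t')P}\Pi F(t')\,dt' .
$$
Then $(D_t+P)\mathcal R_\pm F=\Pi F$ and $\mathcal R_+^*=\mathcal R_-$. We apply the Plancherel theorem in $t$ to $e^{\mp\eta t}G\mathcal R_\pm G^*f$, use \eqref{res} and let $\eta\downarrow0$. This gives $\|G\mathcal R_\pm G^*f\|_{L^2L^2}\lesssim\|f\|_{L^2L^2}$. By \eqref{GL} and \eqref{PiG}, $\|\mathcal R_\pm G^*f\|_\Str\lesssim\|f\|_{L^2L^2}$. By duality, $\|G\mathcal R_\pm F\|_{L^2L^2}\lesssim\|F\|_{\Str'}$. A second use of \eqref{GL} yields
\begin{equation}\label{ret}
\|\mathcal R_\pm F\|_\Str+\|G\mathcal R_\pm F\|_{L^2L^2}\lesssim\|F\|_{\Str'} .
\end{equation}
The homogeneous estimate follows by letting $F$ tend to $\delta_{t=0}\otimes u_0$. If $\Str$ is built on a pair whose time exponent is at most $\min(q,\tilde q)$, we get \eqref{str} by interpolation and density.

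For the corollary we use an argument of Duyckaerts (see \cite{BM}). If $\pm\im z>0$ and $F={\bf 1}_{\pm t<0}\,e^{-itz}(P-z)u$, then $\mathcal R_\pm F=e^{-itz}\Pi u$ for $\pm t<0$. We apply \eqref{ret} with $q=2$ and divide by the common time factor. Real $z$ follow by continuity.
\end{proof}

\section{The Isozaki-Kitada parametrix for small perturbations}

In this section we prove Proposition \ref{small}. We may assume that the sum over $R$ is finite, because its tail applied to $u$ tends to $0$ in $L^1L^2$. Only finitely many derivatives of the symbols below are used. Their estimates are asserted up to that order, which determines $N$.

We use the spaces of \cite{Tat}. For $\lambda\in2^{\mathbb Z}$, with $R$ dyadic, let
$$
\|u\|_{X_\lambda}=\sup_{R\ge1/\lambda}(\lambda/R)^{1/2}\|u\|_{L^2(I\times\{|x|\le R\})},\qquad
\|F\|_{Y_\lambda}=\inf\sum_{R\ge1/\lambda}(R/\lambda)^{1/2}\|F_R\|_{L^2L^2}.
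$$
The infimum is over the decompositions $F=\sum F_R$ with $F_R$ supported in $\{|x|\le R\}$. The space $X_\lambda$ is the dual of $Y_\lambda$, and convolution with a Schwartz function is bounded on $X_1$. The main step is the estimate at frequency one.

\begin{prop}\label{one}
Let $Q=P_0+\sum W_R$ be $(\eps,N)$-small and $L=D_t+Q$. If $u\in C^1(I;\Sch)$ has spatial spectrum in $\{1/2\le|\xi|\le2\}$, then
$$
\|u\|_{\Str\cap X_1}\lesssim\|u(t_0)\|+\|Lu\|_{\Str'+Y_1}.
$$
\end{prop}

Until this is proved, $g$ and $p$ denote the matrix and the symbol of this operator $Q$. The function $\omega(\varrho)=\sum_{R\ge\varrho}\eps_R/R$ is nonincreasing, and
\begin{equation}\label{om}
|g-g_0|\lesssim\eps,\qquad|\partial^\alpha g|\lesssim\jap x^{1-|\alpha|}\omega(|x|)\ \ (\alpha\ne0),\qquad\jap\varrho\omega(\varrho)+\int_0^\infty\omega\lesssim\eps .
\end{equation}
Outgoing regions are defined in terms of the velocity $v=g_0\xi$. We set
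$$
\kappa(x,\xi)=\frac{x\cdot v}{\jap x|v|}.
$$

\begin{lemm}\label{phase}
There is a smooth real function $\varphi$ on $\R^{2d}$ such that
\begin{equation}\label{ph}
|\partial_x^\alpha\partial_\xi^\beta(\varphi-x\cdot\xi)|\lesssim\eps\jap x^{1-|\alpha|},
\end{equation}
and $p(x,\nabla_x\varphi)=p_0(\xi)$ for $1/4<|\xi|<4$, $\kappa>-3/4$. On this set, $m=(\det\partial_x\partial_\xi\varphi)^{1/2}$ satisfies $\dv_x(m^2g\nabla_x\varphi)=0$.
\end{lemm}

\begin{proof}
Let $1/8<|\xi|<8$ and $\kappa(y,\xi)>-7/8$, and fix $\varrho\approx\jap y$. Then $\jap{y+2tv}\approx\varrho+t$ for $t\ge0$. We look for a trajectory of $H_p$ starting above $y$ with final momentum $\xi$, in the form
$$
x(t)=y+2tv+(\varrho+t)X(t),\qquad\zeta(t)=\xi+\Xi(t),
$$
with $X,\Xi$ small in $C_b([0,\infty))$. The equations are
$$
\Xi(t)=\int_t^\infty\partial_xp(x,\zeta)\,dt',\qquad
X(t)-\frac2{\varrho+t}\int_0^tg_0\Xi\,dt'=\frac2{\varrho+t}\int_0^t(g(x)-g_0)\zeta\,dt' .
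$$
The left hand sides define a triangular linear map which is uniformly bounded, as is its inverse. We have $\jap{x(t)}\approx\varrho+t$. So, by \eqref{om}, the right hand sides and their derivatives with respect to $(X,\Xi,y/\varrho,\xi)$ are $O(\eps)$. The contraction principle gives a unique small solution, and
$$
|\partial_y^\alpha\partial_\xi^\beta\Xi(0)|\lesssim\eps\jap y^{-|\alpha|}.
$$
Since $g-g_0$ has compact support, $\zeta(t)=\xi$ and $g(x(t))=g_0$ for large $t$. Hence $p(y,\zeta(0))=p_0(\xi)$. For fixed $\xi$, the flow sends the graph of $y\mapsto\zeta(0)$ into the Lagrangian manifold $\{\zeta=\xi\}$, so the form $\Xi(0)\cdot dy$ is closed. Its domain is star-shaped with respect to $0$. We take its primitive vanishing at $y=0$, multiply it by cutoffs in $\kappa$ and $|\xi|$, and add $y\cdot\xi$. This defines $\varphi$.

Differentiating the eikonal equation in $\xi$, we see that the map $x\mapsto\nabla_\xi\varphi$ sends the field $g\nabla_x\varphi$ to the constant field $v$. Thus $g\nabla_x\varphi$ preserves the pull back $m^2dx$ of the Lebesgue measure.
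\end{proof}

By an amplitude we mean a function $k(x,\xi)$, supported in $\{1/4<|\xi|<4\}$, which is bounded together with its $\xi$ derivatives. We set
$$
J(k)u(x)=(2\pi)^{-d}\int e^{i\varphi(x,\xi)}k(x,\xi)\hat u(\xi)\,d\xi .
$$
The operator $J(k)e^{-i\tau P_0}J(k')^*$ has the kernel
\begin{equation}\label{ker}
(2\pi)^{-d}\int e^{i\Phi}k(x,\xi)\overline{k'(y,\xi)}\,d\xi,\qquad\Phi=(x-y)\cdot\xi-\tau p_0(\xi)+O(\eps|x-y|),
\end{equation}
where, by \eqref{ph}, the remainder may be differentiated in $\xi$. If $|x-y|\ge C|\tau|$, the phase is non stationary and the kernel is $O(\jap{x-y}^{-M})$, with $M$ as large as we need. Taking $\tau=0$, we see that $J(k)$ maps $L^2$ to $L^2\cap L^\infty$. If $|x-y|\le C|\tau|$, then $\Phi/\tau$ has bounded derivatives and Hessian $-2g_0+O(\eps)$. By stationary phase we therefore have, in all cases,
\begin{equation}\label{disp}
\|J(k)e^{-i\tau P_0}J(k')^*\|_{L^1\to L^\infty}\lesssim|\tau|^{-d/2}.
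\end{equation}
The Keel-Tao theorem \cite{KT} says that if $U(t)$ is uniformly bounded into $L^2$ and $\|U(t)U(t')^*\|_{L^1\to L^\infty}\lesssim|t-t'|^{-d/2}$, then $U(t)$ maps into $\Str$, and $F\mapsto\int_{t'>t}U(t)U(t')^*F(t')dt'$ maps $\Str'$ to $\Str$. We use it for the $\mathbb C^2$ valued family $U(t)=(J(k)e^{-itP_0},J(k')e^{-itP_0})$.

We now choose real cutoffs. Let $\psi_1\in C_0^\infty(\{1/4<|\xi|<4\})$ be even and equal to $1$ for $1/2\le|\xi|\le2$. Let $\theta_1=0$ on $(-\infty,-2/3]$ and $\theta_1=1$ on $[-1/2,\infty)$. Let $\theta_2=0$ on $(-\infty,-1/4]$, with $\theta_2(t)+\theta_2(-t)=1$. We set
$$
a=m\,\theta_1(\kappa)\psi_1,\qquad\chi=\theta_2(\kappa)\psi_1,\qquad U_k(\tau)=J(k)e^{-i\tau P_0}J(\chi)^* .
$$
By Lemma \ref{phase},
\begin{equation}\label{inter}
QJ(a)-J(a)P_0=J(k_1+k_2),\qquad k_1=Qa,\quad k_2=-2im\psi_1\,g\nabla_x\varphi\cdot\nabla_x\theta_1(\kappa).
\end{equation}
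Here $\jap x^2k_1$ and $k_2$ are amplitudes, and $k_2$ is supported in $\{\kappa\le-1/2\}$. The next lemma contains the one sided estimates. It is the non stationary phase argument of \cite[Sec.~4]{BT}.

\begin{lemm}\label{out}
For $\tau\ge0$ and any amplitude $k$,
\begin{align}
\|{\bf 1}_{\{\jap x\le\tau/100\}}U_k(\tau)\|_{L^{r'}\to L^2}&\lesssim\jap\tau^{-2},\label{o1}\\
\|\jap x^{3/4}U_{k_1+k_2}(\tau)\|_{L^{r'}\to L^2}&\lesssim\jap\tau^{-5/4}.\label{o2}
\end{align}
\end{lemm}

\begin{proof}
The function $\ell(x)=x\cdot v/|v|+\frac38\jap x$ is Lipschitz, and its derivative in the direction $v/|v|$ is at least $5/8$. For $(y,\xi)\in{\rm supp}\,\chi$, this gives $\ell(y+2\tau v)\ge(\jap y+\tau)/8$. If $\jap x\le\tau/100$, then $\ell(x)\le\tau/50$. If $\kappa(x,\xi)\le-1/2$, then $\ell(x)\le-\jap x/8$. In both cases
$$
|\nabla_\xi\Phi|\ge|x-y-2\tau v|-C\eps|x-y|\gtrsim\jap x+\jap y+\tau,
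$$
so the kernel \eqref{ker} is $O((\jap x+\jap y+\tau)^{-M})$. This proves \eqref{o1} and the part of \eqref{o2} due to $k_2$. For $k_1$, write $\jap x^{3/4}U_{k_1}=\jap x^{-5/4}U_k$ with $k=\jap x^2k_1$. Use \eqref{o1} where $\jap x\le\tau/100$, and the uniform boundedness of $U_k(\tau):L^{r'}\to L^2$ elsewhere.
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
Write $\mathcal A=\|u\|_{\Str\cap X_1}$ and $\mathcal B=\|Lu\|_{\Str'+Y_1}$. It suffices to prove that
\begin{align}
\|u\|_{L^\infty L^2}^2+\|u\|_{X_1}^2&\lesssim\|u(t_0)\|^2+\mathcal A\mathcal B,\label{s1}\\
\|u\|_{L^qL^r}&\lesssim\|u\|_{L^\infty L^2}+\|u\|_{X_1}+\mathcal B.\label{s2}
\end{align}

The $L^\infty L^2$ bound in \eqref{s1} follows by differentiating $\|u(t)\|^2$. Next, we use \eqref{vir} with $\phi=(R^2+|x|^2)^{1/2}$, $R\ge1$. We have $\phi''\ge R^2\phi^{-3}$, $|Q^2\phi|\lesssim\phi^{-3}+\omega(|x|)$ and $|M_\phi u|\lesssim|\nabla u|+|u|$. Also $\re\jap{D_tu,M_\phi u}=\frac12\frac d{dt}\im\jap{u,M_\phi u}$. By the spectral localization, $u$ and $\nabla u$ have comparable norms in $X_1$ and in $\Str$. By \eqref{om}, $\iint\omega(|x|)|u|^2\lesssim\eps\|u\|_{X_1}^2$, and likewise for $\nabla u$. Integrating over $I$, we get
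$$
R^{-1}\|\nabla u\|^2_{L^2(I\times\{|x|\le R\})}\lesssim\|u\|_{L^\infty L^2}^2+\mathcal A\mathcal B+(\eps+R^{-2})\|u\|_{X_1}^2 .
$$
The supremum of the left hand side over $R\ge R_0$ is at least $cR_0^{-1}\|u\|_{X_1}^2$. We take $R_0$ large, then $\eps$ small, and \eqref{s1} follows.

We turn to \eqref{s2}. Let $T_+=J(\chi)J(a)^*$ and $T_-u=\overline{T_+\bar u}$. The kernel of $T_+-\Op(\chi\psi_1)$ is $O(\jap{x-y}^{-M})$. It is also $O((\eps+\jap x^{-1})\jap{x-y})$, by \eqref{ph} and because $\theta_1(\kappa)=1$ on ${\rm supp}\,\chi$. Hence it is $O((\eps+\jap x^{-1})^{3/4}\jap{x-y}^{-d-1})$. Since $\chi(x,\xi)+\chi(x,-\xi)=\psi_1(\xi)$, we obtain
$$
\|u-T_+u-T_-u\|_{L^qL^r}\lesssim\eps^{3/4}\|u\|_{L^qL^r}+\|\jap x^{-3/4}u\|_{L^qL^2}.
$$
The last norm is bounded by $C(\|u\|_{X_1}+\|u\|_{L^\infty L^2})$. By the symmetry $u(t)\mapsto\bar u(-t)$, it remains to estimate $T_+u$.

Let $t_1=\max I$. The adjoint of \eqref{inter} gives $(D_t+P_0)J(a)^*u=J(a)^*Lu-J(k_1+k_2)^*u$. Therefore
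$$
T_+u(t)=U_a(t_1-t)^*u(t_1)+i\int_t^{t_1}U_{k_1+k_2}(t'-t)^*u(t')\,dt'-i\int_t^{t_1}U_a(t'-t)^*Lu(t')\,dt' .
$$
Only nonnegative times appear in the operators $U_k$.

\noindent$\bullet$ The first term, and the contribution of the $\Str'$ part of $Lu$ to the third one, are bounded by the Keel-Tao theorem.

\noindent$\bullet$ By \eqref{o2} and Young's inequality in time, the second term is bounded in $L^qL^r$ by $C\|\jap x^{-3/4}u\|_{L^2L^2}\lesssim\|u\|_{X_1}$.

\noindent$\bullet$ It remains to replace $Lu$ by a function $F$ supported in $\{|x|\le R\}$, $R\ge1$, and to obtain the bound $CR^{1/2}\|F\|_{L^2L^2}$. Split $\R$ into consecutive intervals $I_j$ of length $200R$. For $t\in I_j$, the part $t'\in I_j\cup I_{j+1}$ of the integral is bounded in $L^q(I_j;L^r)$ by
$$
C\|F\|_{L^1(I_j\cup I_{j+1};L^2)}\lesssim R^{1/2}\|F\|_{L^2(I_j\cup I_{j+1};L^2)},
$$
again by the Keel-Tao theorem. These bounds can be summed in $\ell^q$, as $q\ge2$. In the remaining part $t'-t\ge200R$, so \eqref{o1} and Young's inequality give the bound $C\|F\|_{L^2L^2}$.
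\end{proof}

We now sum over frequencies. Let $1=\sum_{\lambda\in2^{\mathbb Z}}\Delta_\lambda$ be a Littlewood-Paley decomposition, where $\Delta_\lambda=\psi(D/\lambda)$ and $\psi$ is real and supported in $\{1/2\le|\xi|\le2\}$. Set
$$
\|u\|_X^2=\sum_\lambda\|\Delta_\lambda u\|_{X_\lambda}^2,\qquad\|F\|_Y^2=\sum_\lambda\|\Delta_\lambda F\|_{Y_\lambda}^2 .
$$
Under dyadic parabolic dilations, these norms scale like $\Str$ and $\Str'$ respectively.

\begin{lemm}\label{sum}
We have $\|Gu\|_{L^2L^2}\lesssim\|u\|_X$ and $\|G^*f\|_Y\lesssim\|f\|_{L^2L^2}$. Moreover, uniformly in $R$,
\begin{equation}\label{com}
\sum_{\lambda R\ge1}\|[\Delta_\lambda,W_R]u\|_{Y_\lambda}^2+\sum_{\lambda R<1}\|\Delta_\lambda W_Ru\|_{Y_\lambda}^2+\|W_R'u\|_Y^2\lesssim\eps_R^2\|u\|_X^2 .
\end{equation}
\end{lemm}

\begin{proof}
We claim that, for any $\psi\in C_0^\infty(\R^d\setminus0)$ and any functions $u_\lambda$,
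\begin{equation}\label{syn}
\Big\|G\sum_\lambda\psi(D/\lambda)u_\lambda\Big\|_{L^2L^2}^2\lesssim\sum_\lambda\|u_\lambda\|_{X_\lambda}^2 .
\end{equation}
This gives the first estimate of the lemma, and the second one by duality.

For $\lambda\ge1$, let $m_\lambda=\lambda^{-1/2}\jap D^{1/2}\psi(D/\lambda)$. The inequality $\sum\|\jap x^lm_\lambda^*f\|^2\lesssim\|\jap x^lf\|^2$ is clear for $l=0,1$, hence holds for $l=s$. Its dual form, together with $\lambda^{1/2}\|\jap x^{-s}u_\lambda\|_{L^2L^2}\lesssim\|u_\lambda\|_{X_\lambda}$, treats the sum over $\lambda\ge1$.

For $\lambda<1$, let $w_\lambda=\psi(D/\lambda)u_\lambda$. The rapid decay of the kernel of $\psi(D/\lambda)$ gives, for all $R>0$ and with norms in $L^2(I\times\{|x|\le R\})$,
$$
\lambda\|w_\lambda\|+\|\nabla w_\lambda\|\lesssim\min\big((\lambda R)^{1/2},(\lambda R)^{d/2}\big)\|u_\lambda\|_{X_\lambda}.
$$
Thus $\|\jap x^{-s}\nabla w_\lambda\|_{L^2L^2}\lesssim\lambda^{1/2}\|u_\lambda\|_{X_\lambda}$, which can be summed. For $d\ge3$, the component $\jap x^{-1}\sum w_\lambda$ is bounded by Schur's test for the matrix $\min((\lambda R)^{-1/2},(\lambda R)^{d/2-1})$, with $R$ dyadic. This proves \eqref{syn}.

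By scaling, it suffices to prove \eqref{com} for $R=1$, and we bound its left hand side by $C\eps_1^2\|Gu\|^2_{L^2L^2}$. Let $\psi_0\in C_0^\infty$ equal $1$ for $|\xi|\le2$. Lemma \ref{err} applies to $W_1'$ and to $\psi_0(D)W_1$, which takes care of the last two terms. For any choice of signs, $A=\sum_{\lambda\ge1}\pm\lambda^{-1/2}\Delta_\lambda$ is bounded in $\Psi^{-1/2,0}$, and $[A,W_1]=D\cdot[A,\gamma_1]D$ with $[A,\gamma_1]\in\Psi^{-3/2,-\infty}$. Hence $\|\jap x^s[A,W_1]u\|\lesssim\eps_1\|Gu\|$. We average the square of this inequality over the signs, and use $\|F\|_{Y_\lambda}\lesssim\lambda^{-1/2}\|\jap x^sF\|_{L^2L^2}$ for $\lambda\ge1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
With $Q_\lambda=P_0+\sum_{\lambda R\ge1}W_R$, we have
$$
(D_t+Q_\lambda)\Delta_\lambda u=\Delta_\lambda\Big(F+G^*f-\sum_RW_R'u\Big)-\sum_{\lambda R\ge1}[\Delta_\lambda,W_R]u-\sum_{\lambda R<1}\Delta_\lambda W_Ru .
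$$
After rescaling the frequency $\lambda$ to $1$, the operator $Q_\lambda$ is $(\eps,N)$-small. We apply Proposition \ref{one} and sum the squares. By Lemma \ref{sum} and the Littlewood-Paley and Minkowski inequalities,
$$
\|u\|_\Str+\|u\|_X\lesssim\|u(t_0)\|+\|F\|_{\Str'}+\|f\|_{L^2L^2}+\eps\|u\|_X .
$$
Since $\|u\|_X\lesssim\|\nabla u\|_{L^2L^2}<\infty$, the last term can be absorbed. We conclude by Lemma \ref{sum}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{spec}}

By Proposition \ref{red}, only Theorem \ref{spec} is left. We first obtain \eqref{res} up to a compact term.

\begin{lemm}\label{fred}
If $u\in\mathcal D(P)$, $z\in\mathbb C$ and $(P-z)u=G^*f$, then, uniformly in $z$,
\begin{equation}\label{ST}
\|Gu\|\lesssim\|f\|+\|Gu\|_{-1/2,-\delta}.
\end{equation}
\end{lemm}

\begin{proof}
Let first $u\in\Sch$, $\eta=|\im z|>0$ and $(P-z)u=G^*f+f_0$. We apply \eqref{GL} to $e^{-itz}u$ on the half line where it decays, sending $t_0$ to infinity. This gives
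$$
\|Gu\|\lesssim\|f\|+\eta^{-1/2}\|f_0\|+\|\jap x^{-1}Gu\| .
$$
Since $G(1-\Theta^2)\in\Psi^{-\infty,0}G$, the last term is at most $C(\|\Theta^2u\|_{1/2,-s}+\|Gu\|_{-1/2,-\delta})$. Now use \eqref{HF} with $\sigma=0$ and $w=\Theta u=HGu$. We have
$$
(P-z)w=\Theta G^*f+\Theta f_0+[P,\Theta]u,\qquad[P,\Theta]\in\Psi^{-\infty,s-1-\nu}G .
$$
Hence $\|w\|_{0,-s-\delta}+\|[P,\Theta]u\|_{0,s+\delta}\lesssim\|Gu\|_{-1/2,-\delta}$ and $\|w\|_{1/2,-s}\lesssim\|Gu\|$. The term containing $f_0$ is controlled with the help of $\eta\|B_\pm w\|^2$. We get
$$
\|\Theta^2u\|_{1/2,-s}^2\lesssim\|f\|\|Gu\|+\eta^{-1}\|f_0\|^2+\|Gu\|_{-1/2,-\delta}^2 .
$$
This proves \eqref{ST} with the extra term $\eta^{-1/2}\|f_0\|$. In this form it extends to $u\in\mathcal D(P)$, by Corollary \ref{sa}. If $z$ is real, we replace it by $z+i\eta$, take $f_0=-i\eta u$ and let $\eta\to0$.
\end{proof}

The theorem will follow from the next two propositions.

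\begin{prop}\label{limit}
Let $u_n\in\mathcal D(P)$ and $z_n\in\mathbb C$ satisfy
$$
(P-z_n)u_n=G^*f_n,\qquad\|Gu_n\|=1,\qquad\|f_n\|\to0 .
$$
Then a subsequence of $Gu_n$ converges weakly to $Gu$, where $u\in\Sch\setminus0$ is an eigenfunction of $P$.
\end{prop}

\begin{prop}\label{supp}
If $u\in\Sch$, $E\in\R$ and $Pu=Eu$, then $u$ has compact support.
\end{prop}

We admit them for the moment.

\begin{proof}[Proof of Theorem \ref{spec}]
The operator $G$ is injective on $L^2$. Applying Proposition \ref{limit} to a constant sequence, and then Proposition \ref{supp}, we see that every eigenfunction belongs to $C_0^\infty$.

Let us prove (iii). Let $u\ne0$ be an eigenfunction. Suppose that a function $\psi$ has a timelike differential near ${\rm supp}\,u$, and let $x_0$ be a point where $\psi$ is maximal on ${\rm supp}\,u$. Then $u$ vanishes on one side of a spacelike hypersurface through $x_0$. By local uniqueness for strictly hyperbolic equations, $u=0$ near $x_0$, which is absurd.

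If $d=2$, any non characteristic covector is timelike for $P$ or $-P$, and such a $\psi$ always exists. Indeed $p=(L_1\cdot\xi)(L_2\cdot\xi)$, with smooth independent vector fields $L_j$. Their orbits are projections of null bicharacteristics, so none of them stays in a compact set. By \cite[Thm.~6.4.1]{DH}, the equation $L_jh_j=-\dv L_j$ then has a smooth real solution on any disc. There $e^{h_j}L_j=\nabla^\perp\psi_j$ for some $\psi_j$, and $p(x,d(\psi_1+\psi_2))=(L_1\psi_2)(L_2\psi_1)\ne0$.

Suppose finally that $H_p^2\psi>0$, and let $x_0$ be as above. If $d\psi(x_0)=0$, then $x_0$ is a strict local minimum of $\psi$. It is thus an isolated point of ${\rm supp}\,u$, which is impossible. Otherwise the level set of $\psi$ is strongly pseudoconvex at $x_0$. H\"ormander's theorem \cite[Thm.~28.3.4]{Ho} says that a solution vanishing on $\{\psi>\psi(x_0)\}$ then vanishes near $x_0$. This is again absurd, and (iii) is proved.

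For (i) we may now assume $d\ge3$. Then, by \eqref{fact}, $u_n\to u$ in $\Sch'$ in Proposition \ref{limit}, so that
\begin{equation}\label{pair}
\jap{u_n,u}\to\|u\|^2>0 .
\end{equation}
The embedding $L^2\subset H^{-1/2,-\delta}$ is compact, so each eigenspace is finite dimensional by \eqref{ST}. Eigenfunctions $u_n$ with pairwise distinct eigenvalues would contradict \eqref{pair}. This proves (i), and with it \eqref{PiG}.

If \eqref{res} were false, \eqref{PiG} would give a sequence as in Proposition \ref{limit} with $u_n=\Pi u_n$. This contradicts (iii) if $d=2$, and \eqref{pair} if $d\ge3$.
\end{proof}

To prove Proposition \ref{limit} at zero energy, we need a Liouville type lemma in the spirit of \cite{AH}. It is false for definite forms.

\begin{lemm}\label{liou}
Let $w\in H^1_{\rm loc}(\R^d\setminus0)$ solve $P_0w=0$ on $\R^d\setminus0$. Assume that, for some $M$,
$$
\int_{|y|<1}|y|^M|w|^2+\int_{|y|>1}\big(|y|^{-1/4}|\nabla w|^2+|y|^{-d}|w|^2\big)<\infty .
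$$
Then $w=0$.
\end{lemm}

\begin{proof}
Extend $w$ to a tempered distribution. Then $P_0w$ is supported at $0$, so $p_0\hat w=\pi$ is a polynomial. Since $\nabla w$ is the sum of a compactly supported distribution and of an element of $\jap y^{1/8}L^2$, we have $\hat w\in H^{-1/8}_{\rm loc}(\R^d\setminus0)$. For $\psi\in C_0^\infty(\R^d\setminus0)$ and $\theta\in C_0^\infty(\R)$, interpolation between $L^2$ and $H^1$ gives
\begin{equation}\label{thin}
\|\psi\,\theta(p_0/\eta)\|_{H^{1/8}}=O(\eta^{3/8}),\qquad\eta\downarrow0 .
\end{equation}
Take $\theta(t)=t\theta_0(t)$ with $\int\theta_0=1$ and test $\hat w$ against this function. We get
$$
0=\lim_{\eta\downarrow0}\frac1\eta\int\pi\psi\,\theta_0(p_0/\eta)=\int_{\{p_0=0\}}\frac{\pi\psi}{|\nabla p_0|}.
$$
Thus $\pi$ vanishes on the real null cone. After relabelling, $p_0=\xi_1^2-p'(\xi')$, and the open set $\{p'>0\}$ is not empty. Dividing, we write $\pi=p_0\pi_1+\xi_1\pi_2(\xi')+\pi_3(\xi')$. Evaluation at $\xi_1=\pm\sqrt{p'}$ shows that $\pi_2=\pi_3=0$.

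Therefore $\hat w-\pi_1$ is supported in the cone. By \eqref{thin} with $\theta=1$ near $0$, it is supported at the origin. So $w$ coincides with a polynomial on $\R^d\setminus0$, and this polynomial is zero because $\int_{|y|>1}|y|^{-d}|w|^2<\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{limit}]
We may assume that $Gu_n\rightharpoonup h$ in $L^2$, and $h\ne0$ by \eqref{ST}. The sequence $Pu_n$ is bounded in $\Sch'$, being the image of $Gu_n$ by a fixed pseudo-differential operator. If $|z_n|\to\infty$ along a subsequence, the equation gives $u_n\to0$ in $\Sch'$, hence $h=0$. So we may assume that $z_n\to E$. Pairing the equation with $u_n$, we find
\begin{equation}\label{flux}
|\im z_n|\,\|u_n\|^2\le\|f_n\|\to0 .
\end{equation}
Since $h\ne0$, it follows that $E$ is real.

\medskip
\noindent\emph{Step 1: regularization.} Let $v_n=\Lambda u_n$, where $\Lambda=\jap D^{-3}$ if $d\ge3$ and $\Lambda=\jap D^{-3}\nabla$ if $d=2$. Then $\|v_n\|_{2,0}\lesssim\|u_n\|$, and $\|v_n\|_{1,-1}+\|\nabla v_n\|_{1,-s}$ is bounded. Hence $v_n$ converges to some $v$ in $H^{0,-3/2}$, and $\nabla v_n\to\nabla v$ in $H^{0,-(1+\nu)/2}$. We have $v\in H^{0,-1}$ and $\nabla v\in H^{0,-s}$, and also $v\in H^{0,-s}$ if $d=2$. Moreover
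\begin{equation}\label{veq}
(Q-z_n)v_n=Kv_n+\Lambda G^*f_n,\qquad K=K_0+\sum_{j=1}^dK_j\partial_j,\quad K_0\in\Psi^{0,-2-\nu},\quad K_j\in\Psi^{0,-1-\nu}.
\end{equation}
Indeed, the lower order terms of $P$ have the form of $K$. So does $[\nabla,Q]u$, viewed as an operator acting on $\nabla u$. This form is preserved under conjugation by $\jap D^{-3}$. Finally $g-\jap D^{-3}g\jap D^3\in\Psi^{-1,-1-\nu}$, so $Q-\jap D^{-3}Q\jap D^3$ has this form too. In the limit, $(Q-E)v=Kv$.

\medskip
\noindent\emph{Step 2: a weighted estimate.} Write $\rho=\jap x$. Let $\mu(\rho)>0$ satisfy $|\mu^{(k)}|\le C_k\rho^{-k}\mu$ for all $k$, and $\rho\mu'\ge(c_0-1)\mu$ with $c_0>0$. We claim that
\begin{equation}\label{M}
\int\mu|\nabla v|^2\le C\int\mu\big(\rho^{-\nu}|\nabla v|^2+\rho^{-2}|v|^2\big),
\end{equation}
where $C$ depends on $\mu$ only through $c_0$ and the $C_k$. With the same uniformity, the calculus gives, for each $l$,
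\begin{equation}\label{K}
\int\mu\rho^{l+2+2\nu}|Kv|^2\lesssim\int\mu\rho^l\big(|\nabla v|^2+\rho^{-2}|v|^2\big).
\end{equation}
Let $\chi\in C_0^\infty(\R;[0,1])$ equal $1$ on $[0,1]$. For $T\ge1$, define $\phi=\Phi(\rho)$ by
$$
\Phi'(\rho)=\mu(1)+\int_1^\rho\mu(\varrho)\chi(\varrho/T)\,d\varrho .
$$
The assumptions on $\mu$ give $\Phi'\lesssim\rho\mu$, and $\Phi'\approx\rho\mu$ for $\rho\le T$. Since $\phi''\ge\min(\Phi'',\Phi'/\rho)$, the function $\phi$ is convex and $\phi''\gtrsim\mu$ for $\rho\le T$. Also $|\partial^\alpha\phi|\lesssim\mu\rho^{2-|\alpha|}$ for $\alpha\ne0$, uniformly in $T$.

For fixed $T$, $\phi$ is a symbol of order one, so we may apply \eqref{vir} to $v_n$ and insert \eqref{veq}. As $M_\phi$ is skew-symmetric, \eqref{flux} gives
$$
|\re\jap{z_nv_n,M_\phi v_n}|\le C_T|\im z_n|\,\|u_n\|^2\to0 .
$$
The term containing $f_n$ tends to $0$, because $\Lambda G^*f_n\to0$ in $H^{0,s}$ and $M_\phi v_n$ is bounded in $H^{0,-s}$. The error terms pass to the limit by the convergences of Step 1. By Fatou's lemma we get, uniformly in $T$,
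$$
\int_{\rho\le T}\mu|\nabla v|^2\lesssim\int\mu\big(\rho^{-\nu}|\nabla v|^2+\rho^{-2}|v|^2\big)+\int\mu|Kv|\big(\rho|\nabla v|+|v|\big).
$$
The Cauchy-Schwarz inequality and \eqref{K} with $l=-\nu$ now give \eqref{M}.

We iterate \eqref{M} with $\mu=\rho^{\min(m,k\nu-2s)}$, $k=1,2,\dots$, which is allowed since $\nu-2s>-1$. This shows that, for $m>-1$,
\begin{equation}\label{boot}
\int\rho^{m-2}|v|^2<\infty\quad\Longrightarrow\quad\int\rho^m|\nabla v|^2<\infty .
\end{equation}

\medskip
\noindent\emph{Step 3: rapid decay.} Let $m_*$ be the supremum of the $m$ such that $\int\rho^{m-2}|v|^2<\infty$. We have $m_*\ge0$, and $m_*\ge2-2s>1/2$ if $d=2$. Suppose that $m_*$ is finite.

If $E\ne0$, let $m=m_*-1/2$ and pair $Ev=Qv-Kv$ with $\rho^m\chi(\rho/T)v$. By \eqref{K} and \eqref{boot}, the right hand side is bounded as $T\to\infty$. Hence $\int\rho^m|v|^2<\infty$, which contradicts the definition of $m_*$.

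If $E=0$, we rescale $v$ at well chosen radii (P\'olya peaks). Let
$$
a_k=\int_{2^k\le\rho<2^{k+1}}\rho^{m_*-2}|v|^2,\qquad\text{so that}\quad\limsup_{k\to\infty}a_k^{1/k}=1 .
$$
There are arbitrarily large $j$ such that
\begin{equation}\label{peak}
a_k\le2^{|k-j|/8}a_j\qquad\text{for all }k\ge0 .
\end{equation}
To see this, let $j$ maximize $k\mapsto2^{-|k-j_0|/8}a_k$. Then \eqref{peak} holds by the triangle inequality, and $j\to\infty$ when $j_0\to\infty$ with $a_{j_0}^{1/j_0}\to1$. For such $j$, set
$$
R=2^j,\qquad\mu_R=(\rho/R)^{m_*+1/4}(1+\rho/R)^{-1/2}.
$$
These weights satisfy the assumptions of Step 2 uniformly. By \eqref{peak},
$$
\int\mu_R\rho^{-2}|v|^2\lesssim R^{-m_*}\sum_k2^{-|k-j|/4}a_k\lesssim R^{-m_*}a_j .
$$
By \eqref{boot}, $\int\mu_R|\nabla v|^2$ is finite. Thus the term $\rho^{-\nu}|\nabla v|^2$ in \eqref{M} can be absorbed outside a fixed ball. Inside this ball it contributes $O(R^{-m_*-1/4})$, which is $O(R^{-m_*}a_j)$ since \eqref{peak} implies $a_j\gtrsim R^{-1/8}$. Therefore
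\begin{equation}\label{unif}
\int\mu_R\big(|\nabla v|^2+\rho^{-2}|v|^2\big)\lesssim R^{-m_*}a_j .
\end{equation}
Let $w_R(y)=(R^{d-2+m_*}/a_j)^{1/2}v(Ry)$. Its $L^2$ norm on $\{1/2\le|y|\le2\}$ is bounded from below. By \eqref{unif}, a subsequence converges to some $w\ne0$, weakly in $H^1_{\rm loc}(\R^d\setminus0)$ and strongly in $L^2_{\rm loc}(\R^d\setminus0)$, and
$$
\int|y|^{m_*+1/4}(1+|y|)^{-1/2}\big(|\nabla w|^2+|y|^{-2}|w|^2\big)<\infty .
$$
By \eqref{unif} and \eqref{K} with $l=0$, $D\cdot g(Ry)Dw_R$ is $O(R^{-\nu})$ in $L^2_{\rm loc}(\R^d\setminus0)$. Hence $P_0w=0$ on $\R^d\setminus0$. Since $m_*\ge0$ and $m_*-9/4>-d$, Lemma \ref{liou} gives $w=0$, a contradiction. Thus, for any $E$, we have $v\in H^{0,l}$ for all $l$.

\medskip
\noindent\emph{Step 4: conclusion.} If $d\ge3$, then $u_n$ converges weakly in $H^{1/2,-1}$ to $u=\jap D^3v$, which belongs to $H^{-3,l}$ for all $l$. By interpolation, $u\in H^{0,l}$ for all $l$. Clearly $Pu=Eu$ and $Gu=h$.

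If $d=2$, the same argument shows that $A=\lim\nabla u_n$ belongs to $H^{-1,l}$ for all $l$. So $\hat A$ is smooth, and $\xi_1\hat A_2=\xi_2\hat A_1$. It follows that $\hat A=i\xi\hat u$ with $\hat u$ smooth, so $u\in H^{0,l}$ for all $l$, and $Gu=h$. Passing to the limit in the gradient of the equation gives $\nabla(P-E)u=0$, hence $Pu=Eu$.

In both cases $u\in\mathcal D(P)$ and $u=(E-z)(P-z)^{-1}u$ for non real $z$. If $u\in H^{\sigma,0}$ with $\sigma\ge0$, Corollary \ref{sa} gives $u\in H^{\sigma+1/2,-s}$. Interpolating with $H^{0,l}$ for $l$ large, we get $u\in H^{\sigma+1/4,0}$. By induction, $u\in\Sch$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{supp}]
Replacing $P$ by $-P$ if necessary, we may assume that $E\ge0$. The maximal subspaces on which $g_0$ is negative definite are proper and form an open subset of a Grassmannian. Hence finitely many of them have trivial intersection, and it suffices to show that ${\rm supp}\,u$ stays within a bounded distance of each one. After a linear change of variables preserving $g_0$, we have $x=(y,y')$, $P_0=-\Delta_y+\Delta_{y'}$, and the subspace is $\{y=0\}$.

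We use the classical convexified logarithmic weight (cf.\ \cite[Sec.~17.2]{Ho}), but in the variable $\varrho=|y|$ only. Let $\sigma=\nu/2$, $\tau\ge1$ and
$$
\phi=\tau(\log\varrho+\varrho^{-\sigma}/\sigma),\qquad\nabla\phi=\tau k\,(y,0),\qquad k=\varrho^{-2}(1-\varrho^{-\sigma}).
$$
We define the multiplier $M=Z\cdot\nabla+c$ by
$$
Z=g(x)(y,0),\qquad c=\tfrac12\dv Z-\alpha,\qquad\alpha=1-\tfrac\sigma2\varrho^{-\sigma}.
$$
We work in $\{\varrho\ge\varrho_0\}$ with $\varrho_0$ large. Since $\jap x\ge\varrho$, we have $Z=(y,0)+O(\varrho^{1-\nu})$, and each derivative of the remainder gains a factor $\varrho^{-1}$. In particular $\dv(kZ)=2kc+O(\varrho^{-2-\sigma})$. Thus $P_\phi=e^\phi(P-E)e^{-\phi}$ satisfies
\begin{equation}\label{conj}
P_\phi w=(Q-U)w+2\tau kMw+O(\varrho^{-1-\sigma})\big(|\nabla w|+\tau\varrho^{-1}|w|\big),
\end{equation}
where
$$
U=E+p(x,\nabla\phi)=E+\tau^2\varrho^{-2}(1-\varrho^{-\sigma})^2\big(1+O(\varrho^{-\nu})\big).
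$$
Let $w\in\Sch$ be supported in $\{\varrho\ge\varrho_0\}$. By \eqref{rel},
\begin{align*}
\re\jap{(Q-U)w,Mw}=\int&\Big((1-\alpha)|\nabla_yw|^2+\alpha|\nabla_{y'}w|^2+O(\varrho^{-\nu})|\nabla w|^2\Big)\\
&+\int\Big(\tfrac12Z\cdot\nabla U+\alpha U+O(\varrho^{-2-\sigma})\Big)|w|^2 ,
\end{align*}
and a direct computation gives
$$
\tfrac12Z\cdot\nabla U+\alpha U=\alpha E+\tau^2\varrho^{-2}\big(\tfrac\sigma2\varrho^{-\sigma}+O(\varrho^{-\nu})\big).
$$
Since $E\ge0$ and $\nu=2\sigma$, we can fix $\varrho_0$ such that, for all large $\tau$,
$$
\re\jap{(Q-U)w,Mw}\gtrsim\mathcal I:=\int\varrho^{-\sigma}\big(|\nabla w|^2+\tau^2\varrho^{-2}|w|^2\big).
$$
We pair \eqref{conj} with $Mw$ and use the positive term $2\tau\int k|Mw|^2$ in the Cauchy-Schwarz inequality. This gives $\mathcal I\lesssim\tau^{-1}(\|\varrho P_\phi w\|^2+\mathcal I)$. Hence $\tau\mathcal I\lesssim\|\varrho P_\phi w\|^2$ for large $\tau$.

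We apply this to $w=e^\phi\chi(\varrho)u$, where $\chi=0$ for $\varrho\le\varrho_0$ and $\chi=1$ for $\varrho\ge2\varrho_0$. The function $P_\phi w=e^\phi[P,\chi]u$ is supported in $\{\varrho_0\le\varrho\le2\varrho_0\}$, and $\phi$ increases with $\varrho$. Therefore
$$
\int_{\varrho\ge2\varrho_0}\varrho^{-2-\sigma}|u|^2\lesssim\tau^{-3}.
$$
Letting $\tau\to\infty$, we obtain $u=0$ for $|y|\ge2\varrho_0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} S. Agmon, L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976).

\bibitem{BM} J.-M. Bouclet, H. Mizutani, \emph{Uniform resolvent and Strichartz estimates for Schr\"odinger equations with critical singularities}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{BT} J.-M. Bouclet, N. Tzvetkov, \emph{On global Strichartz estimates for non trapping metrics}, J. Funct. Anal. 254 (2008).

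\bibitem{Ch} H. Chihara, \emph{Smoothing effects of dispersive pseudodifferential equations}, Comm. PDE 27 (2002).

\bibitem{Do} S. Doi, \emph{Remarks on the Cauchy problem for Schr\"odinger-type equations}, Comm. PDE 21 (1996).

\bibitem{DH} J. J. Duistermaat, L. H\"ormander, \emph{Fourier integral operators II}, Acta Math. 128 (1972).

\bibitem{GS} J.-M. Ghidaglia, J.-C. Saut, \emph{Nonelliptic Schr\"odinger equations}, J. Nonlinear Sci. 3 (1993).

\bibitem{GH} C. Guillarmou, A. Hassell, \emph{Uniform Sobolev estimates for non-trapping metrics}, arXiv:1205.4150.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III, IV}, Springer (1985).

\bibitem{IPT} M. Ifrim, B. Pineau, D. Tataru, \emph{Global solutions for cubic quasilinear ultrahyperbolic Schr\"odinger flows}, arXiv:2504.06230.

\bibitem{IK} H. Isozaki, H. Kitada, \emph{Modified wave operators with time-independent modifiers}, J. Fac. Sci. Univ. Tokyo 32 (1985).

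\bibitem{JKL} E. Jeong, Y. Kwon, S. Lee, \emph{Uniform Sobolev inequalities for second order non-elliptic differential operators}, arXiv:1510.05741.

\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KPRV} C. E. Kenig, G. Ponce, C. Rolvung, L. Vega, \emph{Variable coefficient Schr\"odinger flows for ultrahyperbolic operators}, arXiv:math/0503205.

\bibitem{KRS} C. E. Kenig, A. Ruiz, C. D. Sogge, \emph{Uniform Sobolev inequalities and unique continuation for second order constant coefficient differential operators}, Duke Math. J. 55 (1987).

\bibitem{MMT} J. Marzuola, J. Metcalfe, D. Tataru, \emph{Strichartz estimates and local smoothing estimates for asymptotically flat Schr\"odinger equations}, arXiv:0706.0544.

\bibitem{MT} H. Mizutani, N. Tzvetkov, \emph{Strichartz estimates for non elliptic Schr\"odinger equations on compact manifolds}, arXiv:1406.4593.

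\bibitem{NT} S. Nakamura, K. Taira, \emph{Essential self-adjointness of real principal type operators}, arXiv:1912.05711.

\bibitem{Sa} D. Salort, \emph{The Schr\"odinger equation type with a nonelliptic operator}, Comm. PDE 32 (2007).

\bibitem{ST} G. Staffilani, D. Tataru, \emph{Strichartz estimates for a Schr\"odinger operator with nonsmooth coefficients}, Comm. PDE 27 (2002).

\bibitem{T1} K. Taira, \emph{Strichartz estimates for non-degenerate Schr\"odinger equations}, arXiv:1708.01989.

\bibitem{T2} K. Taira, \emph{Limiting absorption principle and equivalence of Feynman propagators on asymptotically Minkowski spacetimes}, arXiv:2012.07946.

\bibitem{Tat} D. Tataru, \emph{Parametrices and dispersive estimates for Schr\"odinger operators with variable coefficients}, Amer. J. Math. 130 (2008).

\bibitem{Va} A. Vasy, \emph{Essential self-adjointness of the wave operator and the limiting absorption principle on Lorentzian scattering spaces}, arXiv:1712.09650.

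\end{thebibliography}

\end{document}
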